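\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{xpl}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\stem}{\pi^s_{2n-1}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\coker}{\operatorname{coker}}

\title{Holomorphic fillings of exotic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is known that, outside dimension 23, a homotopy sphere bounds a Stein domain only if it bounds a parallelizable manifold. We show that this restriction disappears when the filling may contain compact subvarieties. Every homotopy sphere of odd dimension at least five is the strictly pseudoconvex boundary of a compact complex manifold, and the induced CR structure can be put in any almost contact class.

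This follows from a theorem on singularities. Every element of the stable stem $\pi^s_{2n-1}$ is the framed bordism class of a disjoint union of links of $n$-dimensional isolated complex singularities.
\end{abstract}

\maketitle

\section{Introduction}

A closed manifold of dimension $2n-1$ is \emph{holomorphically fillable} if it is the strictly pseudoconvex boundary of a compact complex manifold. For $n\geq3$ this is the same as carrying a strictly pseudoconvex CR structure~\cite{BdM,HL}. There are two classical sources of such manifolds. One is boundaries of Stein domains. The other is links of isolated singularities, which are filled by a resolution.

E. Brieskorn~\cite{Br} showed that the homotopy spheres in $bP_{2n}$, those bounding parallelizable manifolds, arise in both ways. The remaining homotopy spheres are detected by the cokernel of the $J$-homomorphism~\cite{KM}. Y. Eliashberg asked whether they are Stein fillable. The answer, due to J. Bowden, D. Crowley and A. Stipsicz and to R. Burklund, J. Hahn and A. Senger, is almost always negative.

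\begin{thm}[\cite{BCS1,BHS,BS}]\label{thm:stein}
Let $n\geq3$ and $n\neq12$. A homotopy sphere of dimension $2n-1$ bounds a Stein domain if and only if it lies in $bP_{2n}$. For $n=12$ exactly one nonzero class of $\coker J$ occurs as well.
\end{thm}

Much less is known about links. A. Durfee asked whether every exotic sphere is the link of an isolated singularity. This question is discussed by J. Seade in~\cite[\S1]{Se2}, together with the problem of producing further elements of the homotopy groups of spheres from singularities. Framed links of surface singularities were studied in~\cite{Se1}. In higher dimensions complete intersections give no sphere outside $bP_{2n}$, and the cohomological restrictions on links and on holomorphically fillable manifolds (cf.~\cite{PP,Ko}) say nothing about spheres. To our knowledge, holomorphic fillability had not been decided for any homotopy sphere other than the Stein fillable ones.

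This article decides it for all of them.

\begin{thm}\label{thm:main}
Let $\Sigma$ be a homotopy sphere of dimension $2n-1\geq5$ and let $\xi$ be an almost contact structure on $\Sigma$. Then $\Sigma$ is the strictly pseudoconvex boundary of a compact complex manifold, and the induced CR structure can be taken homotopic to $\xi$.

The same holds for every closed $(n-2)$-connected almost contact manifold $(M^{2n-1},\xi)$, $n\geq 3$, such that $\xi$ is stably trivial as a complex vector bundle.
\end{thm}

If $L$ is the link of a normal isolated singularity $W$ of dimension $n$, then a stable complex trivialization of $TW|_L$ makes $L$ a framed manifold. We call this a \emph{framed link}. Theorem~\ref{thm:main} is deduced by attaching Stein handles from the following result.

\begin{thm}\label{thm:links}
Let $n\geq2$. Every element of $\stem$ is represented by a disjoint union of framed links of normal isolated singularities of dimension $n$.
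\end{thm}

Thus every homotopy sphere of odd dimension at least five is obtained from links by attaching Stein handles, and no invariant of framed bordism is an obstruction in Durfee's question. We do not answer that question itself, since we do not show that our links can be taken to be spheres.

The proof begins with motivic homotopy theory, which represents a class $\alpha\in\stem$ by an affine variety $Z$ with trivial normal bundle. The framing of $Z$ does not extend to a resolved compactification, and the defect is a $K$-theory class supported at infinity. We remove this class by modifications at infinity, which one may think of as making the resolution crepant for the whole tangent bundle. We then pass to a cone and cut it by curves which have highly divisible contact with infinity, so that infinity contributes nothing to the bordism class. The modified spaces are very singular and have excess dimension. But on a cone their equations can be perturbed to give an isolated singularity.

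The passage from motivic classes to polynomial maps follows A. Asok, J. Fasel and M. Hopkins~\cite{AFH}. The use of divisibility on a curve to neglect its points at infinity is adapted from the idea behind A. Suslin's rigidity theorem~\cite{Su}.

Sections~\ref{sec:charts} and~\ref{sec:alg} contain the topological and algebraic preparations. The cone is built in Section~\ref{sec:modif} and its bordism class is computed in Section~\ref{sec:class}. Theorem~\ref{thm:main} and some examples are in Section~\ref{sec:fill}.

\section{Links and framed bordism}\label{sec:charts}

\subsection{Charts}

Fix $n\geq2$ and put $k=n+3$. Relative $K$-groups $K^0(Y,Y')$ are those of the mapping cone of $Y'\to Y$. A class is \emph{negligible} if it vanishes on the $(2n+4)$-skeleton. Any product containing $k$ factors of virtual rank zero is negligible.

A \emph{framing} of a virtual bundle will mean a lift of its classifying map to the $(2n+4)$-connected cover of $BO$. A \emph{complex framing} is defined in the same way with $BU$. On a complex of dimension at most $2n+2$ these are just stable trivializations. If a complex virtual bundle on $Y$ is trivialized on $Y'$ and its class in $K^0(Y,Y')$ is negligible, then the trivialization extends to a complex framing on $Y$.

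\begin{defn}
A \emph{chart} is a triple $(U,E,s)$, where $U$ is a manifold, $E$ is a vector bundle on $U$, and $s$ is a section of $E$. Its \emph{tangent bundle} is $TU-E$ and its \emph{dimension} is $\dim U-\rank E$. It is \emph{algebraic} if $U$ is a smooth complex variety and $E,s$ are algebraic. Dimensions of algebraic charts are complex dimensions.
\end{defn}

No transversality is assumed, and varieties may be disconnected. To \emph{adjoin a variable} in a vector bundle is to replace $U$ by the total space of that bundle. To \emph{adjoin an equation} is to add a summand to $(E,s)$.

Suppose a chart has real dimension $2n-1$, its zero set is compact, and its tangent bundle is framed near the zero set. Then the zero set of a small transverse perturbation of $s$ is a closed framed manifold. Its class in $\stem$ is the \emph{class of the chart}. It is invariant under homotopies of $s$ with compact total zero set.

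\subsection{Cones}

Let $\mathcal L_n\subseteq\stem$ be the set of classes of disjoint unions of framed links. It is closed under addition and $\stem$ is finite, so $\mathcal L_n$ is a subgroup.

\begin{prop}\label{prop:cone}
Let $(U,E,s)$ be a $\C^*$-equivariant algebraic chart of dimension $n$. Assume that
\begin{enumerate}
\item[(i)] $U$ is quasi-affine, and its homogeneous regular functions of positive weight have no common zero;
\item[(ii)] $s^{-1}(0)/\R_+$ is compact, and $TU-E$ has a complex framing near it.
\end{enumerate}
Then the class of the induced chart on $U/\R_+$ lies in $\mathcal L_n$.
\end{prop}

\begin{proof}
Choose homogeneous functions $x_i$ which embed $U$ as a locally closed subvariety of affine space, and homogeneous functions $y_j$ of positive weight with no common zero. For large $M$ the functions $y_j$ and $x_iy_j^M$ have positive weight and embed $U$ equivariantly in some $\C^N\setminus\{0\}$. Then $U/\R_+=U\cap S^{2N-1}$. Let $B\subset U\cap S^{2N-1}$ be a compact neighborhood of the zero set on which the framing is defined.

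Since $U$ is quasi-affine, $E$ is generated by finitely many homogeneous sections. Multiplying them by powers of the $y_j$ gives generators $s_i$ of positive weight. For general constants $a_i$ the section $s'=s+\sum a_is_i$ is transverse to zero. As $\lambda\in\R_+$ tends to $0$, the pull-back $\lambda^*s'$ tends to $s$ uniformly on $B$. So for $\lambda$ less than some $\epsilon$, the linear homotopy from $s$ to $\lambda^*s'$ has no zero on $\partial B$.

It follows that the zero set $W^*$ of $s'$ in $(0,\epsilon)\cdot B$ is a closed $n$-dimensional complex submanifold of the punctured neighborhood $(0,\epsilon)\cdot S^{2N-1}$ of the origin. Its tangent bundle has a stable complex trivialization. By the Remmert--Stein theorem $W^*\cup\{0\}$ is analytic, and its normalization is a finite union of normal isolated singularities. For general small $\lambda$ the manifold $W^*\cap\lambda S^{2N-1}$ represents the class of the chart, and it is bordant in $W^*$ to the union of the links.
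\end{proof}

\subsection{High powers of a line bundle}

\begin{lem}\label{lem:power}
There is an integer $q_0>0$, depending only on $n$, with the following property. Let $q$ be a positive multiple of $q_0$, let $Y$ be a compact $(2n+1)$-manifold, and let $L$ be a complex line bundle on $Y$ with a nowhere zero section $\sigma$ over $\partial Y$. Suppose $TY-L^q$ is framed. Then the zero set of a transverse section of $L^q$ extending $\sigma^q$ represents $0\in\stem$.
\end{lem}

\begin{proof}
Classify $(L,\sigma)$ by a map $(Y,\partial Y)\to(\C P^N,*)$ with $N=n+2$. The class in question is obtained by evaluating on $Y$ the relative Euler class $e(q)$ of $\OO(q)$. This lies in the stable cohomotopy of $(\C P^N,*)$ twisted by $\OO(q)$, and evaluation is additive. So it is enough to make $e(q)$ divisible by $a=|\stem|$.

Let $p_m$ be the self-map of $\C P^N$ raising the coordinates to the power $m$. In any reduced cohomology theory, $p_m^*$ acts on the $i$-th quotient of the skeletal filtration by $m^i$, for $1\leq i\leq N$. Hence the image of $(p_m^*)^N$ consists of multiples of $m$. The group of stable spherical fibrations over $\C P^N$ is finite~\cite{At}, so applying this to $K$-theory shows that some $\OO(q_1)$ is stably fiber homotopy trivial. Then $e(q_1)$ becomes an untwisted reduced cohomotopy class, and $e(q_1m)=p_m^*e(q_1)$. We may take $q_0=q_1a^N$.
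\end{proof}

\section{Algebraic representatives}\label{sec:alg}

\subsection{Affine varieties}

Let $S=\PP^1\times\PP^1$, let $\Delta=\{\delta=0\}$ be the diagonal, and put $S^\circ=S\setminus\Delta$. The surface $S^\circ$ is affine, and the first projection makes it an affine line bundle over $\PP^1$. Let
\[ Q_{2c}=\Bigl\{\sum_{i=1}^c x_iy_i=z(1-z)\Bigr\}\subset\C^{2c+1}. \]
We use the following results from motivic homotopy theory over $\C$, where $\mathbf 1$ is the motivic sphere spectrum.

\begin{thm}\label{thm:motivic}\leavevmode
\begin{enumerate}
\item[(i)] \cite[\S1]{GW} Complex realization $\pi_{s,w}(\mathbf 1)\to\pi_s^s$ is an isomorphism for $s\geq1$ and $-1\leq w\leq s/2+1$.
\item[(ii)] \cite[Theorem 2]{ADF} $Q_{2c}$ is $\mathbb A^1$-weakly equivalent to $(\PP^1)^{\wedge c}$.
\item[(iii)] \cite[Theorem 4.2.2]{AHW} For $X$ smooth and affine, every map $X\to Q_{2c}$ in the $\mathbb A^1$-homotopy category is represented by a morphism of varieties.
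\end{enumerate}
\end{thm}

\begin{prop}\label{prop:Z}
Let $\alpha\in\stem$. For some $b\geq n$ there is a smooth closed subvariety
\[ Z\subset X=(S^\circ)^b\times\C^* \]
of pure dimension $n+b$, with an algebraic trivialization of its normal bundle, such that the following holds. Let $Y$ be a closed framed $(2b+1)$-manifold and let $Y\to X\simeq(S^2)^b\times S^1$ be a map of degree $a$ transverse to $Z$. Then the preimage of $Z$ represents $\pm a\alpha$.
\end{prop}

\begin{proof}
By (i), $\alpha$ lifts to $\pi_{2n-1,n}(\mathbf1)$. A stable class is represented at a finite stage~\cite[Theorem 5.2]{Vo}, so it comes from a pointed motivic map $(\PP^1)^{\wedge b}\wedge\mathbb G_m\to(\PP^1)^{\wedge c}$ with $b=n-1+c$. Compose with the collapse of $X\simeq(\PP^1)^b\times\mathbb G_m$ onto the smash product. By (ii) and (iii) we get a morphism $X\to Q_{2c}$. Topologically it is the collapse $X\to S^{2b+1}$ followed by $\pm\alpha$.

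The subvariety $\{x=0,\ z=0\}$ of $Q_{2c}$ has conormal bundle trivialized by the $dx_i$. It meets the sphere $\{y=\bar x,\ z\in\R\}$, a deformation retract of $Q_{2c}$, transversally in one point. So its Pontryagin--Thom map $Q_{2c}\to S^{2c}$ has degree $\pm1$. The connected group $SO_{2c+1}$ acts transitively on $Q_{2c}$, so a general translate is transverse to our morphism. Let $Z$ be its preimage.

The preimage of $Z$ in $Y$ is then the product of $\pm\alpha$ with the reduced framed bordism class of $Y\to S^{2b+1}$. The latter is the degree $a$, whatever the framing of $Y$.
\end{proof}

\subsection{A curve on the quadric surface}\label{subsec:curve}

In this subsection $\ell\in\{2,3\}$, and $e,m,q$ are positive integers with $q$ even.

\begin{lem}\label{lem:curve}
There are an irreducible curve $C=\{f=0\}\subset S$ of bidegree congruent to $(1,-1)$ modulo $q$, a section $g$ of some $\OO(N\Delta)$, and an affine open set $S_1\subset S$, such that $C\cap\Delta=S_1\cap\Delta\cap\{g=0\}$ is finite and
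\begin{equation}\label{eq:f}
f=a\,g^{eq}+a'\,\delta^{mq+1}\quad\text{on }S_1 .
\end{equation}
Here $a,a'$ are regular sections of line bundles on $S_1$, and $a$ has no zero.
\end{lem}

\begin{proof}
Put $d=eq$ and $\mu=mq+1$. The kernel of $\operatorname{Pic}(\mu\Delta)\to\operatorname{Pic}(\Delta)$ is a complex vector space. Hence $\OO(1,-1)|_{\mu\Delta}$ has a $d$-th root $\mathcal N$. For large $j$ the bundle $\mathcal N(j,j)$ has a section $g'$ with finite zero scheme $\Xi$. Also $\OO(dj+1-\mu,dj-1-\mu)$ is very ample and has no $H^1$. So $g'^d$ lifts to a section $f$ of $\OO(dj+1,dj-1)$, and by Bertini's theorem a general lift defines an irreducible curve.

For large $N$, a general section $g$ of $\OO(N\Delta)$ vanishing on $\Xi$ generates the ideal of $\Xi$ in $\mu\Delta$ near $\Xi$. There $g'$ is a unit multiple of $g$ on $\mu\Delta$. This gives (\ref{eq:f}) on a sufficiently small affine neighborhood $S_1$ of $\Xi$.
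\end{proof}

Put $S'=S^\circ\cup S_1$, which is not compact. In the total space of $\OO((Ne-m)\Delta)$ over $S'$ consider the surface
\[ \Gamma=\{g^e=\delta^mv\}. \]
It is the union of an open copy of $S^\circ$ and of the affine lines lying over the points of $C\cap\Delta$. The section $f/\delta^{mq}$ of $\mathcal M=\OO(C-mq\Delta)$ extends to $\Gamma$ by
\begin{equation}\label{eq:ftilde}
\tilde f=f/\delta^{mq}\ \text{ over }S^\circ,\qquad \tilde f=a\,v^q+a'\delta\ \text{ over }S_1 .
\end{equation}
The zero set $\tilde C$ of $\tilde f$ maps homeomorphically to $C$.

For a locally closed algebraic subset $Y\subseteq\Gamma$, let $\GG(Y)$ be the compactly supported stable cohomotopy group of $Y$ twisted by $TS-\C$. An element is represented by a vector bundle $V_1$ on $Y$, a continuous section with compact zero set of a bundle $V_2$ on an open subset of $V_1$, and a stable isomorphism $V_2-V_1\cong TS-\C$ near that zero set. By transversality $\GG(S^\circ)=\Omega_2^{\mathrm{fr}}(S^\circ)$. For $x\in\GG(S^\circ)$ let $\deg x$ be the degree over $\PP^1$ of the corresponding framed surface.

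If $C$ has bidegree $(d_1,d_2)$, then $TS-\mathcal M$ has degree $(2+mq)(d_1+d_2)-2d_1d_2$ on $C$. This is an integral combination of $2d_1$ and $2d_2$. So it equals $(\ell-1)R\cdot C$ for some line bundle $R$ on $S$. Complex vector bundles on an irreducible curve are topologically classified by rank and degree. We may therefore fix a stable complex isomorphism
\[ \mathcal M+R^\ell-R\cong TS-\C\quad\text{near }\tilde C. \]
With it, a variable $z\in R$ and the equations $\tilde f=0$, $z^\ell=0$ define an element $\gamma\in\GG(\Gamma)$.

\begin{lem}\label{lem:gamma}
We have $\gamma\equiv x$ modulo $\frac q2\,\GG(\Gamma)$ for some $x\in\GG(S^\circ)$ with $\deg x\equiv\pm\ell$ modulo $q/2$.
\end{lem}

\begin{proof}
The open set $S^\circ\subset\Gamma$ gives the exact sequence
\[ \GG(S^\circ)\longrightarrow\GG(\Gamma)\longrightarrow\GG(\Gamma\setminus S^\circ)=\Z^{C\cap\Delta}\longrightarrow\Omega_1^{\mathrm{fr}}(S^\circ)=\Z/2 . \]
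So $(2,\ldots,2)$ is the image of some $\gamma'\in\GG(\Gamma)$. On each line of $\Gamma\setminus S^\circ$ the equations of $\gamma$ are $v^q=z^\ell=0$. Hence $\gamma$ maps to $(q\ell,\ldots,q\ell)$, and $\gamma-\frac{q\ell}2\gamma'$ comes from some $x\in\GG(S^\circ)$.

A general fiber of $S^\circ\to\PP^1$ is an affine line which is closed in $\Gamma$. Restriction to it extends $\deg$ to a homomorphism $\GG(\Gamma)\to\Z$. Its value on $\gamma$ is $\ell$ times the degree of $C$ over $\PP^1$, which is $\pm\ell$ modulo $q$.
\end{proof}

\section{Modifications at infinity}\label{sec:modif}

\subsection{The compactification}

Fix $0\neq\alpha\in\stem$ and $\ell\in\{2,3\}$. Put $\kappa=\prod_{j=1}^{k-1}(\ell^j-1)$, and fix a positive integer $q$ divisible by
\[ q_0,\qquad \kappa\cdot k!,\qquad 2|\stem| . \]

Let $Z\subset X$ be as in Proposition~\ref{prop:Z}, and let $t$ be the coordinate on $\C^*$. Resolve the closure of $Z$ in $S^b\times\C$ by blow-ups with centers outside $Z$, and call the result $\bar Z$. Let $D_0=\{t=0\}$, and for $1\leq i\leq b$ let $D_i$ be the pull-back of $\Delta$ from the $i$-th factor. We use the same names on any variety over $\bar Z$, and write $\delta_i$ for the canonical section of $\OO(D_i)$. Then $Z=\bar Z\setminus\bigcup D_i$. By construction $\bar Z$ has an ample line bundle $A$ given by a divisor supported outside $Z$.

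For a chart over $\bar Z$, its \emph{relative tangent bundle} $T$ is its tangent bundle minus $T(S^b\times\C)$, normalized to have rank zero. Since $Z$ is affine, the normal framing gives an algebraic isomorphism $TZ\oplus\OO^c\cong TX|_Z$. So the relative tangent bundle of $\bar Z$ defines a class $\tau\in K^0(\bar Z,Z)$.

A coherent sheaf supported outside $Z$ also defines such a class, by a locally free resolution, and this is additive on exact sequences~\cite{BFM}. Clearing the poles of the above isomorphism expresses $\tau$ as a difference of two such sheaves. Filtering them we obtain
\[ \tau=\tau_0+\cdots+\tau_b, \]
where $\tau_i$ is an integral combination of coherent sheaves supported on $D_i$.

\subsection{Flag modifications}

Let $F$ be the variety of flags $F_1\subset\cdots\subset F_\nu\subset\C^{\nu+1}$, with $\nu\geq1$. Put $h_j=\det F_j^*$, $h=h_1$, and
\[ E_F=\bigoplus_{j=1}^\nu h_j^{\oplus(\nu+1-j)}=h^{\oplus\nu}\oplus E' . \]
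This bundle is globally generated. A general section $s_F$ has a single transverse zero $p$, since its components determine $F_1,F_2,\ldots$ in turn by linear equations. Let
\[ \Omega=\{(y,s')\in F\times H^0(E_F):s'(y)=0\},\qquad\omega=(p,s_F). \]
The map $\Omega\to H^0(E_F)$ is proper, and it is \'etale at the only point $\omega$ over $s_F$. So it is an isomorphism over a principal affine neighborhood of $s_F$. Let $\Omega^\circ$ be the preimage of this neighborhood. We obtain two facts.
\begin{enumerate}
\item[(a)] The components of $s'-s_F$ generate the ideal of $\omega$ in $\OO(\Omega^\circ)$.
\item[(b)] Every line bundle on $F$ has a section over $\Omega$ which is nonzero at $\omega$.
\end{enumerate}
For (b), take such a section over $\Omega^\circ$ and clear its denominator.

Now let $P$ be the product of $\bar Z$ with finitely many flag varieties. Let $\varphi:\OO^\nu\to V$ be a map of vector bundles on $P$ which is an isomorphism off $D_i$. On $P\times F$ put
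\[ E_V=(V\otimes h)\oplus E',\qquad\mathcal E=\bigl(V\otimes H^0(h)\bigr)\oplus H^0(E'). \]
The evaluation map $\mathcal E\to E_V$ is onto, and $\varphi$ carries $s_F$ to a section $\varphi(s_F)$ of $\mathcal E$.

\begin{defn}
A \emph{modification of index $i$} of a chart over $P$ consists of taking its product with $F$, and adjoining a variable $s'\in\ker(\mathcal E\to E_V)$ and the equation $s'=\varphi(s_F)$ in $\mathcal E$.
\end{defn}

The new zero set is proper over the old one. Off $D_i$ the new chart is the product of the old one with $(\Omega,H^0(E_F),s'-s_F)$, whose zero scheme is the point $\omega$. We embed $Z$ in $P$ and in $P\times F$ by means of the points $p$. The modification preserves the dimension, and it adds to the relative tangent class in $K^0(P\times F,Z)$ the term
\begin{equation}\label{eq:change}
(TF-E_F)-h\cdot(V-\OO^\nu).
\end{equation}

Let $\Pi$ be the direct sum of the Picard groups of the flag factors of $P$ and the free abelian group on $A,\OO(D_0),\ldots,\OO(D_b)$, written multiplicatively. Its elements are line bundles on $P$. Once the fibers at the points $p$ are trivialized, they have \emph{canonical trivializations} on $Z$, in which $\delta_i=1$. So the augmentation ideal $I\subset\Z[\Pi]$ maps to $K^0(P,Z)$.

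We call the elements of the ideal $\kappa I+I^k$, and their images, \emph{small}. By the binomial theorem $L^q-1$ is small for each $L\in\Pi$.

\begin{lem}\label{lem:bundle}
Let $y\in K^0(P,Z)$ be an integral combination of coherent sheaves supported on $D_i$. There is a map $\varphi:\OO^\nu\to V$ as above such that $V-\OO^\nu\equiv y$ modulo small classes.
\end{lem}

\begin{proof}
Write $D=D_i$ and choose an ample $\Lambda\in\Pi$. Every coherent sheaf $\mathcal F$ supported on $D$ is a quotient of a sheaf
\[ \mathcal B=(\Lambda^{-j}|_{MD})^{\oplus N}, \]
where $q$ divides $M$ and $\Lambda^j$ is globally generated. The class $N\Lambda^{-j}(1-\OO(-MD))$ of $\mathcal B$ is small. So the kernel of $\mathcal B\to\mathcal F$ is congruent to $-\mathcal F$. Repeating this finitely often gives a sheaf of projective dimension at most one, and further repetitions preserve this property.

Hence $y\equiv-\mathcal F$ for a single sheaf $\mathcal F$ of projective dimension at most one, and so $y\equiv\mathcal F'=\ker(\mathcal B\to\mathcal F)$. Since $\mathcal Ext^2(\mathcal F,\OO)=0$, the sheaf $\mathcal Ext^1(\mathcal F',\OO)$ is a quotient of
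\[ \mathcal Ext^1(\mathcal B,\OO)=(\Lambda^j(MD)|_{MD})^{\oplus N}. \]
As $\OO(D)$ is globally generated, there is a surjection $\OO^\nu\to\mathcal Ext^1(\mathcal F',\OO)$ with $\nu\geq1$. Its kernel is a vector bundle $V^*$. Dualizing gives $0\to\OO^\nu\to V\to\mathcal F'\to0$.
\end{proof}

\begin{prop}\label{prop:flags}
After finitely many modifications of $\bar Z$, the relative tangent class is congruent, modulo small and negligible classes, to
\[ -\sum_{i=0}^b\sum_{j=1}^r(L_{i,j}-1). \]
Here each $L_{i,j}$ is a line bundle on the product of the flag factors of index $i$, and $L_{i,1}$ is trivial.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:bundle} to $y=\tau_i$ and modify. By (\ref{eq:change}) this replaces the summand $y$ with $(1-h)y+(TF-E_F)$, modulo small classes. The class $(1-h)y$ is again a combination of sheaves supported on $D_i$, so we may repeat the step with it. After $k$ steps the remaining multiple of $\tau_i$ is negligible.

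The sum $\theta_i$ of the terms $TF-E_F$ of index $i$ is an integral combination of classes $L-1$, with $L$ a line bundle on the flag factors of index $i$. Modulo $\kappa I$ we may take all its coefficients to be negative. Do this for each $i$, and pad the lists with trivial bundles.
\end{proof}

From now on $P$ is the final product. We fix an ample $H\in\Pi$ which is the product of $A$ and a line bundle on the flag factors.

\subsection{Towers of roots}

Fix $i$ and omit it from the notation. Put $L_0=L_{r+1}=\OO$. By (b), for $0\leq j\leq r$ the bundle $L_j^qL_{j+1}^{-1}$ has a section $\sigma_j'$ on the product of the spaces $\Omega$ of index $i$ which equals $1$ at $\omega$. We take $\sigma_0'=1$. For a large multiple $M$ of $q$, independent of $i$, each
\[ \sigma_j=\delta^M\sigma_j' \]
extends to a regular section of $L_j^qL_{j+1}^{-1}(MD)$ on the whole chart, vanishing along $D$. On the zero set of the chart, $\sigma_j$ is nonzero off $D$. Put
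\[ e=q^{r+1},\qquad m=M(1+q+\cdots+q^r). \]

Apply Section~\ref{subsec:curve} with these $e,m,q,\ell$. For $i\geq1$ let $B_0=\OO(ND_i)$, and let $u_0$ be the pull-back of $g$ from the $i$-th factor. For $i=0$ let $B_0=H^{-1}$ and $u_0=0$. In both cases define $B_{j+1}=B_j^q(-MD)$. Adjoin variables $u_j\in L_jB_j$, for $1\leq j\leq r+1$, and the equations
\begin{equation}\label{eq:tower}
u_j^q=\sigma_ju_{j+1}\quad\text{in }(L_jB_j)^q,\qquad0\leq j\leq r.
\end{equation}
Write $v=u_{r+1}$ and $\sigma=\prod_j\sigma_j^{q^{r-j}}$. By successive substitution, $u_0^e-\sigma v$ is a linear combination of the equations (\ref{eq:tower}) with regular coefficients. On the zero set we have $\sigma=\delta^m$, hence
\begin{equation}\label{eq:rel}
u_0^e=\delta^mv .
\end{equation}

The tower adds to the tangent class the term
\[ \sum_{j=1}^{r+1}L_jB_j-\sum_{j=0}^r(L_jB_j)^q\equiv\sum_{j=1}^r(L_j-1) \]
modulo small classes, because $B_j$ is a $q$-th power in $\Pi$ for $j\geq1$. Adjoin the towers for all $i$. By Proposition~\ref{prop:flags} there is then a small $\rho\in I$ such that
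\begin{equation}\label{eq:small}
T-\rho\ \text{ is negligible in }K^0(P,Z).
\end{equation}

We write $v_i$ for the last variable of the tower of index $i$. Restrict the chart to the open set which lies over $(S')^b$ and on which $v_0\neq0$. Since $\OO(D_0)$ is trivialized by means of $t$, the variable $v_0$ lies in $H^{-e}$ minus its zero section. Let $\C^*$ act with weight $q^{j-1}$ on the variable $u_j$ of index $0$, and trivially on everything else. The chart is equivariant. It satisfies (i) of Proposition~\ref{prop:cone}, because $H$ is ample and $U$ is an invariant open subset of a vector bundle over $H^{-e}$ minus its zero section.

\begin{lem}\label{lem:proper}
The zero set lies in $\{t=0\}$, and its quotient by $\R_+$ maps properly to $\Gamma^b$ by $(v_1,\ldots,v_b)$. If the first equation of the tower of index $0$ is omitted, then the part of the quotient with $|t|\leq1$ is still proper over $\Gamma^b$.
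\end{lem}

\begin{proof}
By (\ref{eq:rel}) we have $\delta_0^mv_0=0$, so $t=0$, and $v_i\in\Gamma$ for $i\geq1$. Normalize $|v_0|=1$. The zero set of the flag modifications is proper over $S^b\times\C$. Over a compact subset of it the $\sigma_j$ are bounded. The equations (\ref{eq:tower}) with $j\geq1$ then bound all the $u_j$ in terms of $v$, by descending induction.
\end{proof}

\subsection{The framing}

For $L\in\Pi$ we may adjoin a variable $z\in L$ and the equation $z^\ell=0$. We call this a \emph{thickening}. It leaves the zero set unchanged and adds $L-L^\ell$ to the tangent class.

Let $\UU$ be the unit circle bundle of $H^{-e}$ over $\C P^{N'}\times(S')^b\times\prod F$. Here $N'$ is large, and the hyperplane bundle of $\C P^{N'}$ takes the place of $A$. Every element of $\Pi$ is a line bundle on $\UU$, with $\OO(D_0)$ trivial. The direction of $v_0$ and a classifying map for $A$ give a map $U/\R_+\to\UU$.

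\begin{lem}\label{lem:thick}
There are $\Lambda_1,\ldots,\Lambda_w\in\Pi$ such that $\rho+\sum_j(\Lambda_j-\Lambda_j^\ell)$ is negligible in $K^0(\UU)$.
\end{lem}

\begin{proof}
The Adams operation $\psi^\ell$ acts on $I^j/I^{j+1}$ by $\ell^j$. So $\kappa I\subset(\psi^\ell-1)I+I^k$, and $\rho\equiv(\psi^\ell-1)\rho'$ modulo $I^k$ for some $\rho'\in I$. It suffices to write $\rho'=\sum_j(\Lambda_j-1)$ in $K^0(\UU)$.

Say that $L\in\Pi$ has a complement if $L$ plus a sum of elements of $\Pi$ is an integer in $K^0(\UU)$. Then $-(L-1)$ is a sum of the required form. The elements with a complement are closed under products. They include the bundles $(F_j/F_{j-1})^{\pm1}$ of the flag factors. They include $L=\OO(D_i)^{\pm1}$, because $S'$ is a noncompact connected $4$-manifold, so that $(L-1)^2=0$ and $L+L^{-1}=2$. They include $H^{\pm1}$, because $H^e=1$ on $\UU$ and $H^{\pm1}-1$ is nilpotent, hence torsion. These elements generate $\Pi$ as a monoid.
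\end{proof}

Thicken by $\Lambda_1,\ldots,\Lambda_w$, and call the resulting chart $\KK$. It has dimension $n+b$.

Over $X$, in the canonical trivializations, all the variables and equations which we have adjoined make sense on $X$ itself. They define a chart $\KK_X$, and the part of $\KK$ over $X$ is the restriction of $\KK_X$ to $Z$. In comparing the two we keep the flag coordinates in small balls about the points $p$.

\begin{prop}\label{prop:framing}
The relative tangent bundle of $\KK$ has a complex framing on $U/\R_+$. Over $X$ this framing is induced by the normal framing of $Z$ and a framing of the relative tangent bundle of $\KK_X$.
\end{prop}

\begin{proof}
Put $\hat\rho=\rho+\sum_j(\Lambda_j-\Lambda_j^\ell)$, regarded as a virtual bundle. By (\ref{eq:small}), $T-\hat\rho$ has a complex framing extending its canonical trivialization on $Z$. By Lemma~\ref{lem:thick}, $\hat\rho$ has a complex framing pulled back from $\UU$. Their sum is a framing of $T$.

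Choose the classifying map of $A$ to be constant on $Z$, up to homotopy, in accordance with the canonical trivialization. Over $Z$ the map to $\UU$ then factors through $X\times S^1$, where $S^1$ records the argument of $v_0$. The canonical trivializations of the elements of $\Pi$ are also pulled back from $X\times S^1$. So over $Z$ our framing differs from the canonical one by a change of framing pulled back from $X\times S^1$. Make the same change on $\KK_X$.
\end{proof}

\section{The class of the link}\label{sec:class}

\subsection{A pairing}

Let $\gamma_1,\ldots,\gamma_b\in\GG(\Gamma)$. Pull back representatives to the zero set of $\KK/\R_+$ by $v_1,\ldots,v_b$, extend them to a neighborhood by a retraction, and adjoin their variables and equations. The resulting chart has real dimension $2(n+b)-1-2b=2n-1$. Its zero set is compact by Lemma~\ref{lem:proper}. It is framed by Proposition~\ref{prop:framing}, because each $\gamma_i$ cancels one copy of $TS$. We denote its class by
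\[ \langle\gamma_1,\ldots,\gamma_b\rangle\in\stem . \]
This is unchanged by homotopy and stabilization of the representatives, and it is additive in each $\gamma_i$.

\begin{prop}\label{prop:algebraic}
For the element $\gamma$ of Section~\ref{subsec:curve} we have $\langle\gamma,\ldots,\gamma\rangle\in\mathcal L_n$.
\end{prop}

\begin{proof}
We must adjoin the equations $\tilde f(v_i)=0$ to $\KK=(U,E,s)$ algebraically. Fix $i\geq1$. Let $U_1\subset U$ be the part over $S_1$ in the $i$-th factor. Let $U_2$ be the part of $U\setminus D_i$ where all modifications of index $i$ take values in $\Omega^\circ$. These invariant open sets cover the zero set.

The two expressions in (\ref{eq:ftilde}) define sections $\tilde f_1$ of $\mathcal M$ on $U_1$ and $\tilde f_2$ on $U_2$. By (\ref{eq:f}), their difference on $U_1\cap U_2$ is $a\,(v^q-(g^e/\delta^m)^q)$. This is a regular multiple of
\[ v-g^e/\delta^m=\delta^{-m}(\sigma v-g^e)+v\,(1-\sigma/\delta^m). \]
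The first term is a combination of the equations (\ref{eq:tower}). The function $1-\sigma/\delta^m$ is pulled back from the product of the spaces $\Omega^\circ$ and vanishes at $\omega$. By (a) it is a combination of the equations of the modifications. Thus
\[ \tilde f_1-\tilde f_2=\phi(s) \]
for an equivariant homomorphism $\phi:E\to\mathcal M$ on $U_1\cap U_2$.

Glue two copies of $E\oplus\mathcal M$ by $(y,y')\mapsto(y,y'+\phi(y))$. We obtain an equivariant extension of $E$ by $\mathcal M$ on $U_1\cup U_2$, in which $(s,\tilde f_1)$ and $(s,\tilde f_2)$ form one section. Do this for each $i\geq1$, and adjoin the variables $z_i\in R$ and the equations $z_i^\ell=0$.

The result is an equivariant algebraic chart of dimension $n$. After a smooth splitting of the extensions, its quotient by $\R_+$ is a chart defining $\langle\gamma,\ldots,\gamma\rangle$, since the new equations restrict to $\tilde f(v_i)$ on the old zero set. The framing is complex, so Proposition~\ref{prop:cone} applies.
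\end{proof}

\subsection{Evaluation}

\begin{prop}\label{prop:value}
For $x\in\GG(S^\circ)$ we have $\langle x,\ldots,x\rangle=\pm\,\ell^w(\deg x)^b\,\alpha$.
\end{prop}

\begin{proof}
The zero set of the chart defining this class lies over a compact subset of $(S^\circ)^b$. Let $u_1$ be the first variable of the tower of index $0$. The first equation of that tower is the section $\delta_0^Mu_1$ of $H^{-q}$. Omit it, restrict to $|t|\leq1$, and perturb the other equations. By Lemma~\ref{lem:proper} we get a compact $(2n+1)$-manifold $Y$, with boundary at $|t|=1$ and with $TY-H^{-q}$ framed. The class $\langle x,\ldots,x\rangle$ is that of the chart $(Y,H^{-q},\delta_0^Mu_1)$.

The boundary $\partial Y$ lies over $X$, where $H$ is canonically trivialized. In this trivialization the omitted section is the function $u_1$. It has no zero on $\partial Y$, since before the perturbation $u_1^{q^r}=v_0\neq0$ there. Deform the section, without creating zeros on $\partial Y$, so that on a collar it passes linearly from $u_1/|u_1|$ at the boundary to the constant $1$. The zeros outside the collar represent $0$ by Lemma~\ref{lem:power}. The zeros in the collar form the framed hypersurface $\{u_1\in\R_{<0}\}$ of $\partial Y$.

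Consider now the chart $\KK_X/\R_+$ with the same equation omitted, with the $b$ copies of $x$ adjoined, and with the conditions $|t|=1$ and $u_1\in\R_{<0}$. It has compact zero set and defines a closed framed $(2b+1)$-manifold $Y'\to X$, which we may take transverse to $Z$. By Proposition~\ref{prop:framing}, the hypersurface above is framed bordant, up to sign, to the preimage of $Z$ in $Y'$.

It remains to find the degree of $Y'\to X\simeq(S^2)^b\times S^1$. Each flag modification has one transverse solution. Each tower of index $i\geq1$ determines its variables uniquely and transversally. The same is true of the remaining equations of index $0$, given $u_1\in\R_{<0}$ modulo $\R_+$. Each thickening contributes $\ell$, and each copy of $x$ contributes $\deg x$. So the degree is $\pm\ell^w(\deg x)^b$, and Proposition~\ref{prop:Z} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:links}]
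The integer $q/2$ annihilates $\stem$. So Lemma~\ref{lem:gamma} and Proposition~\ref{prop:value} give
\[ \langle\gamma,\ldots,\gamma\rangle=\langle x,\ldots,x\rangle=\pm\,\ell^{w+b}\alpha . \]
By Proposition~\ref{prop:algebraic} this lies in $\mathcal L_n$. Carrying out the construction for $\ell=2$ and for $\ell=3$, we find that the subgroup $\mathcal L_n$ contains $2^i\alpha$ and $3^j\alpha$ for some $i,j$. Hence it contains $\alpha$.
\end{proof}

\section{Fillings and examples}\label{sec:fill}

\subsection{Attaching Stein handles}

We use Eliashberg's theorem in the following form.

\begin{thm}[\cite{El}, {\cite[Chapter 8]{CE}}]\label{thm:eliash}
Let $V$ be a compact complex manifold of dimension $n\geq3$ with strictly pseudoconvex boundary. Let $V'$ be obtained from $V$ by attaching handles of index at most $n$, and suppose the complex structure extends to an almost complex structure on $V'$. Then the extension is homotopic, relative to $V$, to a complex structure for which $\partial V'$ is strictly pseudoconvex.
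\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\pi_{2n-1}(BU)=0$, every almost contact structure on a homotopy sphere is stably trivial as a complex bundle. So it suffices to prove the second statement.

A stable complex trivialization of $\xi$ frames $M$. By Theorem~\ref{thm:links} there is a framed bordism $W$ from a union $L$ of framed links to $M$. Adding the link of a smooth point, we may assume $L$ is nonempty. The framing gives $W$ a stable complex structure which restricts to the given ones on $L$ and $M$.

By framed surgery in its interior we make $W$ $(n-1)$-connected. As $M$ is $(n-2)$-connected, the pair $(W,M)$ is $(n-1)$-connected. Since $n-1\leq\dim W-4$, Wall's theorem~\cite{Wa} gives a handle decomposition of $W$ on $M$ with all indices at least $n$. Dually, $W$ is built on $L$ with handles of index at most $n$.

By~\cite[Lemma 3.6]{BCS1}, see also~\cite[\S2.1]{BCS2}, such a stably complex cobordism can be replaced with an almost complex one which has the same bound on indices and induces the given almost contact structures at both ends. Resolve Milnor neighborhoods of the singularities to obtain a compact complex manifold $V$ with strictly pseudoconvex boundary $L$. Now apply Theorem~\ref{thm:eliash} to $V\cup_LW$.
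\end{proof}

The singularities cannot in general be replaced with smoothable ones.

\begin{cor}
Let $n\geq3$ and $n\neq12$. If a union of framed links represents a nonzero element of $\coker J$ in dimension $2n-1$, then one of the singularities is not smoothable.
\end{cor}

\begin{proof}
The class is represented by a homotopy sphere $\Sigma\notin bP_{2n}$~\cite{KM}, whose framing induces an almost contact structure. If all the singularities were smoothable, we could use their Milnor fibers for $V$ in the last proof. This would give a Stein filling of $\Sigma$, contrary to Theorem~\ref{thm:stein}.
\end{proof}

\subsection{Examples}

\begin{xpl}
There are eight oriented homotopy $9$-spheres, two of which lie in $bP_{10}$. There are three oriented homotopy $13$-spheres, and $bP_{14}=0$~\cite{KM}. So six spheres of dimension $9$ and two of dimension $13$ carry strictly pseudoconvex CR structures but bound no Stein domain. In each dimension $8j+1\geq9$, the same holds for the homotopy spheres which bound no spin manifold.
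\end{xpl}

\begin{xpl}
For $j\geq2$ the standard sphere $S^{8j-1}$ has an almost contact class which contains no Stein fillable contact structure~\cite{BCS2}. By Theorem~\ref{thm:main} this class contains a strictly pseudoconvex CR structure. Thus $S^{8j-1}$ carries both a Stein fillable contact structure and one which is holomorphically fillable but not Stein fillable. Manifolds with this property were asked for in~\cite[\S3]{PP}.
\end{xpl}

\end{document}
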